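# A Square-Root Law for Private Distribution Testing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, the worst-case cost of differential privacy in distribution testing. Let $\mathcal P$ be any set of distributions over an alphabet of size $n$. Suppose that, without privacy, $m$ samples suffice to tell $p\in\mathcal P$ from $d_{\rm TV}(p,\mathcal P)\ge\alpha/2$ with constant error. We show that $\mathcal P$ can be tested at distance $\alpha$, with $(\varepsilon,0)$-differential privacy and both error probabilities at most $\beta$, from
$$\tilde O\left(m\sqrt{\frac{\log(1/\beta)}{\varepsilon}}+\frac{\log(1/\beta)}{\alpha\varepsilon}+\frac{\log(1/\beta)}{\alpha^2}\right)$$
samples. The hidden factor is polylogarithmic in $n$ and in the bound itself. Each of the three terms is necessary. The standard general conversion uses $O(m\log(1/\beta)/\varepsilon)$ samples.

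For estimation the cost is smaller. If a functional is Lipschitz in total variation and can be estimated to within $\alpha$ from $m$ samples, then its plug-in estimate with Laplace noise has error $3\alpha$ from $O(m\log m/\alpha+1/\alpha^2+1/(\alpha\varepsilon))$ samples.

## 1 Introduction

An analyst who holds samples from an unknown distribution $p$ often wants to know whether $p$ belongs to a model $\mathcal P$. The model may be a single distribution, or it may express independence, a shape constraint or a parametric form. When the samples describe people, the answer should also be differentially private [DMNS06]. How many more samples does that take?

Cai, Daskalakis and Kamath [CDK17] initiated the finite-sample study of this question. They recorded a folklore conversion that makes any tester private, with error $\beta$, at a multiplicative cost of $O(\log(1/\beta)/\varepsilon)$. They then improved on it for identity testing by exploiting the form of the $\chi^2$ statistic. Later improvements have likewise treated one problem at a time, each with its own low-sensitivity statistic.

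We show that no special structure is needed. Suppose that $\mathcal P$, over an alphabet of size $n$, can be tested non-privately at distance $\alpha$ from $m$ samples. Our main result, Theorem 1, is that for every $\eta>0$ it can be tested privately at distance $\alpha+\eta$ from
$$\tilde O\left(m\sqrt{\frac{\log(1/\beta)}{\varepsilon}}+\frac{\log(1/\beta)}{\eta\varepsilon}+\frac{\log(1/\beta)}{\eta^2}\right)\tag{1}$$
samples. The folklore overhead can thus always be replaced by its square root. In Section 4 we prove that, for $\eta=\alpha$, no term of (1) can be improved beyond logarithmic factors. We also prove that some dependence on $n$ is unavoidable.

For example, take constant distance and error. The testers of [ADK15] for monotonicity, unimodality and log-concavity become private with $\tilde O(\sqrt{n/\varepsilon}+1/\varepsilon)$ samples. The tester of [CDKS18] for conditional independence of two bits given an $n$-valued variable becomes private with $\tilde O(n^{6/7}/\sqrt\varepsilon+1/\varepsilon)$ samples.

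The bound is also of interest without privacy. Setting $\varepsilon=1$ shows that every distribution tester can be boosted to error $\beta$ with a multiplicative overhead of about $\sqrt{\log(1/\beta)}$, where majority voting pays $\log(1/\beta)$.

Our second result, Theorem 2, concerns estimating $d_{\rm TV}(p,\mathcal P)$ or any other Lipschitz functional. Here $\varepsilon$ need not multiply $m$ at all. The reason is that, at constant accuracy and up to a constant factor in that accuracy, the plug-in estimator of *every* such functional is sample-optimal within a logarithmic factor.

These results concern sample complexity. Our tester uses the given one as a black box, but it is not computationally efficient. Also, (1) is optimal in the worst case over properties, and a particular property may be cheaper.

**Approach.** A private test must, in effect, withstand $k\approx\log(1/\beta)/\varepsilon$ changes to its dataset. Repetition achieves this with $k$ disjoint blocks of $m$ samples. We instead average the tester over all $m$-subsets of about $m\sqrt k$ samples. A typical subset now contains $\sqrt k$ altered points, so we cannot argue that the alterations go unseen.

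We use a different fact: if $q$ is $(\alpha+\eta)$-far from $\mathcal P$, the tester rejects every distribution within $\eta$ of $q$. The proof has three steps.

1. A *rounding step* shows that a random $m$-subset of an altered dataset looks like an i.i.d. sample from a random distribution near $q$. The error is quadratic in the sampling rate, which is the source of the square root.
2. A *denoising step* removes the sampling noise from that random distribution. We show that the tester is insensitive to this noise, although the noise may be large in total variation. This improves an additive term $k/\eta^2$ to the optimal $k/\eta$.
3. A *repair step* handles the null hypothesis, where the tester has no robustness guarantee. We show that, with very high probability, a sample from the null can be randomly edited into an accepted dataset with non-negligible probability.

**Related Work.** After [CDK17] and [ADR18], the sample complexity of private identity testing at constant error was settled in [ASZ18]. For constant distance, (1) recovers their bound up to logarithmic factors. For small distance their specialized bound is better. There are also sharp or nearly sharp results for closeness [Zha21], independence [ADKR19], simple hypotheses [CKMSU19] and smooth two-sample problems [Kim26]. For general properties, recent work still uses the $1/\varepsilon$ conversion [DDTZ26]. The black-box mechanisms of [NRS07, LRSS25, SS26] apply to arbitrary functions, and beat that conversion only when the function already has a very small failure probability.

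Without privacy, the $\sqrt{\log(1/\beta)}$ dependence was found for identity testing in [DGPP18], which asked for a general technique in the high-confidence regime. Closeness and independence were treated in [DGKPP21].

The closest work in technique is that of Blanc and Valiant [BV25], following [BLMT22]. They use correlation rounding [Mon08, RT12] to show that subsampling from $O(m^4\log^2n)$ points reduces adaptive contamination to oblivious contamination. Our rounding step follows their strategy, with an accounting that depends on the number of altered points and allows rare events. The denoising step draws on the gradient complexity of [Eld18] and on chaining with mutual information [AAV18]. The repair step is in the spirit of reverse hypercontractivity [MOS13]. Obtaining privacy from a noisy distance to a set of datasets is standard [DL09, HKMN23].

Private estimators of particular symmetric functionals appear in [AKSZ18]. Theorem 2 uses the moment matching method developed for symmetric properties [Val11, WY16], but assumes no symmetry. Near-optimality of the plug-in estimator was shown for the Wasserstein distance in [NR22].

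## 2 Preliminaries

Let $\Sigma=[n]$ with $n\ge2$. Logarithms are natural. Throughout, $\varepsilon,\eta\in(0,1]$, $\beta\in(0,1/3]$, and $C$ denotes a sufficiently large absolute constant. We write $\hat x$ for the empirical distribution of a dataset $x$, $d_H$ for Hamming distance, and $A^{+k}=\{x:d_H(x,A)\le k\}$. For a vector $z\ge0$, $\mathrm{Poi}(z)$ is the law of a vector of independent Poisson counts with means $z_x$.

**Definition 1.** An algorithm $\mathcal M$ is *$\varepsilon$-private*, or $(\varepsilon,0)$-differentially private, if $\Pr[\mathcal M(x)\in E]\le e^\varepsilon\Pr[\mathcal M(x')\in E]$ for all events $E$ whenever $d_H(x,x')\le1$.

**Definition 2.** A *property* is a nonempty set $\mathcal P$ of distributions on $\Sigma$. An *$(\alpha,\beta)$-tester* for $\mathcal P$ receives i.i.d. samples from $p$. With probability at least $1-\beta$, it accepts if $p\in\mathcal P$ and rejects if $d_{\rm TV}(p,\mathcal P)\ge\alpha$.

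We use two standard results.

- *The Laplace mechanism* [DMNS06]. If changing one sample moves a statistic by at most $s$, then adding $\mathrm{Laplace}(s/\varepsilon)$ noise to it is $\varepsilon$-private.
- *Marton's inequality* [Mar86]. Any law $\nu$ on $\Sigma^N$ can be coupled with $q^N$ so that the expected Hamming distance is at most $\sqrt{N\,\mathrm{KL}(\nu\|q^N)/2}$.

For nonnegative vectors $a,b$, let
$$H^2(a,b)=\sum_x(\sqrt{a_x}-\sqrt{b_x})^2,\qquad \mathrm{KL}(a\|b)=\sum_x\Big(a_x\log\frac{a_x}{b_x}-a_x+b_x\Big),\qquad \|g\|_a^2=\sum_xa_xg_x^2 .$$
Recall that $H$ is a metric, that $H^2(a,b)$ is at most both $\|a-b\|_1$ and $\mathrm{KL}(a\|b)$, and that $\mathrm{KL}(\mathrm{Poi}(a)\|\mathrm{Poi}(b))=\mathrm{KL}(a\|b)$. We measure a signed perturbation $v$ of a distribution $q$ by
$$\rho_q(v)=\sum_{x:\,v_x\ne0}\frac{v_x^2}{\max\{q_x,|v_x|\}} .$$

**Lemma 1.** *Let $q$ be a distribution, let $a,b\ge0$, and let $g,v,w$ be real vectors.*

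*(a) $\rho_q(v)$ is nondecreasing in each $|v_x|$, $\rho_q(v)\le\|v\|_1$, and $\rho_q(v+w)\le4\rho_q(v)+4\rho_q(w)$.*

*(b) $H^2(a,q)\le\rho_q(a-q)\le6H^2(a,q)\le6\,\mathrm{KL}(a\|q)$.*

*(c) $|\langle g,v\rangle|\le\|g\|_q\sqrt{\rho_q(v)}+\|g\|_\infty\,\rho_q(v)$.*

*(d) $\|g\|_q^2\le2\|g\|_a^2+4\|g\|_\infty^2\,\rho_q(a-q)$.*

*(e) If $a\le Rb$ coordinatewise and $R\ge e$, then $\mathrm{KL}(a\|b)\le5(\log R)H^2(a,b)$.*

*(f) If $U\sim q^N$ and $V$ is a discrete random variable, then $\mathbf E\,\rho_q(\mathbf E[\hat U\mid V]-q)\le6I(U;V)/N$.*

*Proof.* (a) Each summand increases with $|v_x|$, is at most $|v_x|$, and grows by at most a factor 4 when $|v_x|$ doubles.

(b) We have $\max\{q_x,|a_x-q_x|\}\le(\sqrt{a_x}+\sqrt{q_x})^2\le6\max\{q_x,|a_x-q_x|\}$.

(c) Apply Cauchy–Schwarz where $|v_x|\le q_x$, and use $|g_x|\le\|g\|_\infty$ elsewhere.

(d) If $a_x<q_x/2$, the $x$-th summand of $\rho_q(a-q)$ is at least $q_x/4$.

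(e) Put $s^2=a_x/b_x$. Since $\log s\le s-1$, we have $s^2\log s^2-s^2+1\le(2s+1)(s-1)^2$, which settles $s\le2$. For $s>2$ the left side is at most $s^2\log R\le4(s-1)^2\log R$.

(f) By convexity and the independence of the $U_i$,
$$\mathbf E\,\mathrm{KL}(\mathbf E[\hat U\mid V]\,\|\,q)\le\frac1N\sum_iI(U_i;V)\le\frac{I(U;V)}N.$$
Now apply (b). ∎

## 3 A First Upper Bound

This section obtains the square root with a weaker additive term. Fix an $(\alpha,1/100)$-tester $T$ for $\mathcal P$ that uses $m$ samples. Majority voting produces one from an $(\alpha,1/3)$-tester at constant cost. Let $f_0(z)$ be the probability that $T$ accepts samples from the distribution $z$.

For $N\ge2m$ and $y\in\Sigma^N$, let $F(y)$ be the probability that $T$ accepts the entries of $y$ at a uniformly random sequence of $m$ distinct positions. Define
$$A=\{y\in\Sigma^N:F(y)\ge1/2\}.$$
If $p\in\mathcal P$, then $F$ has mean at least $0.99$ under $p^N$, so $p^N(A)\ge0.98$. We will show that a sample from a far distribution is unlikely even to come close to $A$. For a real $\ell\ge1$ and an integer $k\ge0$, put
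$$L=\ell+k\log(nN)+2 .\tag{2}$$

**Lemma 2.** *Suppose that $q^N(A^{+k})\ge e^{-\ell}$ and $N\ge20m\sqrt L$. Then there are an integer $N'\in[N/2,N]$, a random dataset $X^*\in\Sigma^{N'}$, a finite-valued random variable $S$, and a distribution $z_S$ determined by $S$, such that, with $q_S=\mathbf E[\hat X^*\mid S]$:*

1. *$\mathbf Ef_0(z_S)\ge0.4$;*
2. *$\mathbf E\,d_{\rm TV}(z_S,q_S)\le k/N$ and $\mathbf E\,\mathrm{KL}(q_S\|q)\le2L/N$;*
3. *$\mathrm{KL}(\mathrm{law}(X^*)\|q^{N'})\le\ell$ and $I(X^*;S)\le L$.*

*Proof.* Draw $X$ from $q^N$ conditioned on $A^{+k}$, so that $\mathrm{KL}(\mathrm{law}(X)\|q^N)\le\ell$. Let $Y$ be uniform among the points of $A$ within distance $k$ of $X$. Since $A$ is invariant under permuting positions, the pairs $W_i=(X_i,Y_i)$ are exchangeable.

Define a reference law on pairs by
$$\pi(x,y)=q_x\Big[\Big(1-\frac1N\Big)\mathbf 1_{y=x}+\frac1{nN}\Big].$$
Under $\pi^N$, the conditional probability of $y$ given $x$ is at least $\frac14(nN)^{-k}$ whenever $d_H(x,y)\le k$. Hence $\mathrm{KL}(\mathrm{law}(W)\|\pi^N)\le L$.

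For $0\le t<N$, let
$$\kappa_t=\mathbf E\,\mathrm{KL}\big(\mathrm{law}(W_{t+1}\mid W_1,\dots,W_t)\,\|\,\pi\big).$$
By exchangeability and convexity, $\kappa_t$ is nondecreasing. By the chain rule, $\sum_t\kappa_t\le L$. Thus $\kappa_t\le2L/N$ for $t\le N/2$. The range $[0,N/2]$ contains at least $N/(4m)$ consecutive steps of length $m$. So some $t$ with $t+m\le N/2$ satisfies $\kappa_{t+m}-\kappa_t\le8mL/N^2$.

Set $S=(W_1,\dots,W_t)$ and $X^*=(X_{t+1},\dots,X_N)$, and let $w_S$ be the law of $W_{t+1}$ given $S$. Its first marginal is $q_S$. Let $z_S$ be its second marginal. By exchangeability and the chain rule,
$$\mathbf E\,\mathrm{KL}\big(\mathrm{law}(W_{t+1},\dots,W_{t+m}\mid S)\,\|\,w_S^m\big)=\sum_{i=0}^{m-1}(\kappa_{t+i}-\kappa_t)\le\frac{8m^2L}{N^2}.$$
The tester accepts $(Y_{t+1},\dots,Y_{t+m})$ with probability $\mathbf EF(Y)\ge1/2$. Pinsker's inequality therefore gives $\mathbf Ef_0(z_S)\ge1/2-2m\sqrt L/N\ge0.4$.

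Item 2 follows from $\Pr[X_{t+1}\ne Y_{t+1}]\le k/N$ and $\kappa_t\le2L/N$. Item 3 follows by data processing, since $I(W_{>t};W_{\le t})\le\mathrm{KL}(\mathrm{law}(W)\|\pi^N)$. ∎

**Proposition 1.** *If $d_{\rm TV}(q,\mathcal P)\ge\alpha+\eta$ and $N\ge C(m\sqrt L+L/\eta^2)$, then $q^N(A^{+k})\le e^{-\ell}$.*

*Proof.* Otherwise Lemma 2 and Pinsker's inequality give $\mathbf E\,d_{\rm TV}(z_S,q)\le k/N+\sqrt{L/N}\le\eta/4$. Since $f_0\le0.01$ within distance $\eta$ of $q$, Markov's inequality yields $\mathbf Ef_0(z_S)\le0.26$, a contradiction. ∎

Take $\ell=3$ and $k=\lceil4/\varepsilon\rceil$, and accept when $d_H(X,A)+\mathrm{Laplace}(1/\varepsilon)\le k/2$. This gives the following.

**Corollary 1.** *With $\lambda=\log\frac{nm}{\eta\varepsilon}$, the property $\mathcal P$ has an $\varepsilon$-private $(\alpha+\eta,1/3)$-tester that uses $O\big(m\sqrt{\lambda/\varepsilon}+\lambda/(\eta^2\varepsilon)\big)$ samples.*

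## 4 Roadblocks to a Cheaper Conversion

Before sharpening Corollary 1, we identify the limits of any general conversion. We use the coupling method of [ASZ18].

Suppose an $\varepsilon$-private algorithm accepts a random dataset $X$ with probability at least $1-\beta$, and accepts $Y$ with probability at most $\beta\le1/8$. Then every coupling of $X$ and $Y$ satisfies
$$D:=\mathbf E\,d_H(X,Y)\ge\frac{\log(1/\beta)}{12\,\varepsilon}.\tag{3}$$
Indeed, with probability at least $1/2$, both $d_H(X,Y)\le4D$ holds and the acceptance probability at $X$ is at least $1/2$. Privacy then gives $\beta\ge\frac14e^{-4\varepsilon D}$, which implies (3).

We will use one coupling twice. Let $s$ be even and let $Z$ be a random half of $[s]$. Then $j$ uniform draws from $Z$ can be coupled with $j$ uniform draws from $[s]$ at expected distance at most $\binom j2/s$. To see this, average over $Z$. After $r$ distinct values have appeared, the next draw gives mass $2/s$ to each of them and spreads the remainder evenly over the other values. Its law is within $r/s$ of uniform, and we couple the draws one at a time.

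### 4.1 Every term is necessary

**Proposition 2.** *Let $\alpha\le1/8$ and $m\ge1/\alpha^2$. There is a property on $O(m^2)$ symbols that has an $(\alpha/2,1/3)$-tester with $O(m)$ samples, but for which every $\varepsilon$-private $(\alpha,\beta)$-tester with $\beta\le1/8$ needs*
$$M=\Omega\left(m\sqrt{\frac{\log(1/\beta)}\varepsilon}+\frac{\log(1/\beta)}{\alpha\varepsilon}+\frac{\log(1/\beta)}{\alpha^2}\right)$$
*samples.*

*Proof.* Let $s$ be the least even integer that is at least $(\alpha m)^2$. Let $\mathcal P=\{p^*\}$, where $p^*$ gives mass $1/2-\alpha$ to each of two heavy symbols and spreads mass $2\alpha$ evenly over $s$ light symbols.

The non-private tester estimates the two heavy masses and the total light mass to within $\alpha/100$, using $O(1/\alpha^2)$ samples. It rejects if an estimate differs from its value under $p^*$ by more than $\alpha/50$. If the estimates are accurate and an $\alpha/2$-far distribution survives, then its light part is $1/5$-far from uniform. The tester detects this from $O(\sqrt s)$ light samples [Pan08], which takes $O(\sqrt s/\alpha)=O(m)$ samples in all.

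For the first term of the lower bound, move all the light mass evenly onto a random half of the light symbols. The result is $\alpha$-far from $p^*$. The number of light samples is $\mathrm{Bin}(M,2\alpha)$, so the coupling above has $D\le2\alpha^2M^2/s\le2M^2/m^2$. Apply (3).

For the other terms, move mass $\alpha$ from one heavy symbol to the other. There is a coupling with $D=\alpha M$, which gives the second term. The KL divergence per sample is $O(\alpha^2)$, while a test with errors $\beta$ requires total divergence $\Omega(\log(1/\beta))$. This gives the third term. ∎

### 4.2 The alphabet size cannot be ignored

On a very large alphabet, a single rare sample can serve as a proof that $p\in\mathcal P$, in the sense of [CG18]. A private tester cannot rely on it.

**Proposition 3.** *For every $m\ge16$ and $\varepsilon\le1$, there is a property with $\log n=O(m^2/\varepsilon)$ that has a $(1/8,1/3)$-tester with $O(m)$ samples, but whose $\varepsilon$-private $(1/2,1/8)$-testers need $\Omega(m/\varepsilon)$ samples.*

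*Proof.* Let $s$ be the least even integer that is at least $m^2/\varepsilon$. The alphabet consists of $[s]$ and a name $\langle Z\rangle$ for each half $Z$ of $[s]$. Put $p\in\mathcal P$ if, for some $Z$, it is supported on $Z\cup\{\langle Z\rangle\}$ and gives $\langle Z\rangle$ mass at least $1/m$.

The non-private tester takes the first name $\langle Z\rangle$ among $O(m)$ samples, and rejects if there is none. It then checks that $O(1)$ fresh samples lie in $Z\cup\{\langle Z\rangle\}$. This is sound, because a $1/8$-far distribution has mass at least $1/8-1/m\ge1/16$ outside every such set.

The uniform distribution on $[s]$ is $1/2$-far from $\mathcal P$. Compare it with the member of $\mathcal P$ that, for a random $Z$, gives $\langle Z\rangle$ mass $1/m$ and is otherwise uniform on $Z$. With $M$ samples there is a coupling with $D\le M/m+M^2/s$. By (3), $M=\Omega(m/\varepsilon)$. ∎

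## 5 A Private Tester for Every Property

We now prove the main result.

**Theorem 1.** *Let $\mathcal P$ be any property of distributions on $[n]$ that has an $(\alpha,1/3)$-tester with $m$ samples. Put $\lambda=\log\frac{nm\log(1/\beta)}{\eta\varepsilon}$. Then $\mathcal P$ has an $\varepsilon$-private $(\alpha+\eta,\beta)$-tester whose sample complexity is*
$$O\left(\lambda^2m\sqrt{\frac{\log(1/\beta)}\varepsilon}+\frac{\lambda\log(1/\beta)}{\eta\varepsilon}+\frac{\lambda\log(1/\beta)}{\eta^2}\right).$$

We keep $T$, $f_0$ and $A\subseteq\Sigma^N$ from Section 3. Let $K_1$ be the following channel from $\Sigma^2$ to $\Sigma$. With probability $1/N$ it outputs a uniform symbol, and otherwise it outputs one of its two inputs, chosen by a fair coin. Applying $K_1$ independently to $N$ consecutive pairs defines a channel $K$ from $\Sigma^{2N}$ to $\Sigma^N$. We write $K(x,A)$ for the probability that it maps $x$ into $A$. The absolute constant $C_1$ is fixed in Claim 3.

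> **Algorithm 1: A private tester for $\mathcal P$**
>
> **Input:** the tester $T$; parameters $\varepsilon,\beta$; a dataset $X\in\Sigma^{2N}$.
>
> 1. Set $k\leftarrow\lceil2\log(2/\beta)/\varepsilon\rceil$ and $\tau\leftarrow(nN)^{-C_1\log(2/\beta)}$.
> 2. Set $A\leftarrow\{y\in\Sigma^N:F(y)\ge1/2\}$.
> 3. Set $B\leftarrow\{x\in\Sigma^{2N}:K(x,A)\ge\tau\}$.
> 4. Accept if $d_H(X,B)+\mathrm{Laplace}(1/\varepsilon)\le k/2$. Otherwise reject.

*Proof of Theorem 1.* We need three claims. The first two carry out the denoising step, and the third is the repair step.

We begin by extending $f_0$ to all vectors $z\ge0$. Let $\mu=200m$. Draw a multiset with counts $\mathrm{Poi}(\mu z)$. Reject if it has fewer than $m$ points, and otherwise run $T$ on $m$ of its points drawn without replacement. Let $f(z)$ be the acceptance probability. The function $f$ is smooth, and for $z\neq0$,
$$f(z)=\Pr[\mathrm{Poi}(\mu\|z\|_1)\ge m]\cdot f_0(z/\|z\|_1).$$
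By Chebyshev's inequality, $f\ge f_0-0.01$ on distributions.

**Claim 1.** *For all $z\ge0$, $\|\nabla f(z)\|_z^2\le\mu$. Moreover, for each $t\ge2\mu$ there is a map $g_t:\mathbb N^n\to\mathbb R^n$ such that, for all $z\ge0$ and $V\sim\mathrm{Poi}(tz)$,*
$$\mathbf E\,\|g_t(V)-\nabla f(z)\|_z^2\le2\mu^2/t .$$

*Proof.* For a smooth function $h$, write
$$Q_j(h)=\sum_{x_1,\dots,x_j}z_{x_1}\cdots z_{x_j}\big(\partial_{x_1}\cdots\partial_{x_j}h(z)\big)^2.$$
Let $G$ be bounded, let $t>0$, and let $\bar G(z)=\mathbf E\,G(V)$ for $V\sim\mathrm{Poi}(tz)$. Parseval's identity for Charlier polynomials (see [LP11, Theorem 1.1]) states that
$$\mathbf E\,G(V)^2=\sum_{j\ge0}\frac{Q_j(\bar G)}{j!\,t^j}.$$
Applying it with $t=\mu$ shows that the numbers $w_j=Q_j(f)/(j!\,\mu^j)$ sum to at most 1. In particular, $\|\nabla f(z)\|_z^2=\mu w_1\le\mu$.

Now let $t\ge2\mu$. Let $G_t(V)$ be the probability that the test defining $f$ accepts after each point of $V$ is retained independently with probability $\mu/t$. Then $\bar G_t=f$. Differentiating the Poisson weights shows that $g_t(V)_x=t\,(G_t(V+e_x)-G_t(V))$ has mean $\partial_xf(z)$ for every $z$. Applying the identity to each coordinate gives
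$$\sum_xz_x\mathbf{Var}[g_t(V)_x]=\sum_{j\ge1}\frac{Q_{j+1}(f)}{j!\,t^j}=\mu\sum_{j\ge1}(j+1)\Big(\frac\mu t\Big)^jw_{j+1}\le\frac{2\mu^2}t .\qquad∎$$

**Claim 2.** *Let $L$ be as in (2), and let $d_{\rm TV}(q,\mathcal P)\ge\alpha+\eta$. Then $q^N(A^{+k})\le e^{-\ell}$ provided that*
$$N\ge C\Big(m\sqrt{L\log(nN)}\,\log L+\frac L\eta+\frac\ell{\eta^2}\Big).$$

*Proof.* Suppose not, and take $X^*,S,z_S,q_S$ from Lemma 2. Write $\rho=\rho_q$. We will choose a small absolute constant $c<1$, and then $C$ large in terms of $c$. The constants in $O(\cdot)$ depend on neither.

*Isolating the noise.* By Marton's inequality, there is $U\sim q^{N'}$ with $\mathbf E\,d_H(U,X^*)\le\sqrt{N'\ell/2}$. Take $U$ conditionally independent of $S$ given $X^*$, so that $I(U;S)\le L$. Define
$$\Delta=\mathbf E[\hat U\mid S]-q .$$
Lemma 1(a), (b), (f) and Lemma 2 give
$$\mathbf E\,\rho(\Delta)=O(L/N),\qquad\mathbf E\,\rho(z_S-q)=O(L/N).\tag{4}$$
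Subtracting $\Delta$ brings $z_S$ close to $q$:
$$\mathbf E\|z_S-\Delta-q\|_1\le\mathbf E\|z_S-q_S\|_1+\mathbf E\|\hat X^*-\hat U\|_1\le\frac{2k}N+2\sqrt{\frac\ell N}\le\frac\eta{100}.\tag{5}$$

*A Lipschitz envelope.* Let $\Lambda=cN/L$, so that $2/\eta\le\Lambda\le N$. For $u\in\mathbb R^n$ and $s\in[0,1]$, define
$$\Phi(u)=\max_{z\ge0}\big\{f(z)-\Lambda\|z-u\|_1\big\},\qquad u_s=z_S-s\Delta,\qquad\varphi(s)=\mathbf E\,\Phi(u_s).$$
The maximum is attained, $\Phi\le1$, and $\Phi$ is Lipschitz. Clearly $\varphi(0)\ge\mathbf Ef(z_S)\ge0.39$.

Suppose $\|u-q\|_1\le\eta/2$. If $\|z-q\|_1\le\eta$ and $z\ne0$, then $z/\|z\|_1$ is within $\eta$ of $q$ in total variation, so $f(z)\le0.01$. Also $f(0)=0$. If $\|z-q\|_1>\eta$, the penalty is at least 1. Thus $\Phi(u)\le0.01$, and (5) gives $\varphi(1)\le0.03$.

We reach a contradiction by showing that $|\varphi'(s)|\le0.1$ for almost every $s$.

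*The derivative.* The variable $S$ takes finitely many values. So, for almost every $s$ and for all values of $S$, the map $s\mapsto\Phi(u_s)$ is differentiable at $s$, and $(u_s)_x\ne0$ whenever $\Delta_x\ne0$. Fix such an $s$. Write $u=u_s$, and let $z$ be a maximizer for $u$, chosen as a function of $S$. Define
$$\psi_x=\begin{cases}\partial_xf(z)&\text{if }z_x>0,\\-\Lambda\,\mathrm{sign}(u_x)&\text{if }z_x=0.\end{cases}$$
A positive coordinate of $z$ can be moved in either direction, so optimality gives $\|\psi\|_\infty\le\Lambda$.

For $s'$ near $s$, consider the feasible point obtained from $z$ by subtracting $(s'-s)\Delta_x$ from each positive coordinate $x$. Its objective value is a lower bound on $\Phi(u_{s'})$, with equality at $s'=s$, and has derivative $-\langle\psi,\Delta\rangle$ there. Hence
$$\varphi'(s)=-\mathbf E\langle\psi,\Delta\rangle .$$

*Samples from $z$ reveal little.* Let $u_+$ and $u_-$ be the positive and negative parts of $u$. Since $z\ge0$, we have $\|z-u\|_1=\|z-u_+\|_1+\|u_-\|_1$. Comparing $z$ with the feasible point $u_+$ shows that $\|z-u_+\|_1\le1/\Lambda$. As $u\le z_S+q$, every $z_x$ is at most 3. Also $|u_+-q|\le|u-q|$ coordinatewise, so (4) and Lemma 1(a) give
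$$\mathbf E\,\rho(z-q)=O(1/\Lambda).\tag{6}$$
Let $r_x=q_x+1/(n\Lambda)$. Then $z\le3n\Lambda\,r$ and $H^2(z,r)\le2\rho(z-q)+2/\Lambda$. By Lemma 1(e),
$$\mathbf E\,\mathrm{KL}(z\|r)=O(\log(nN)/\Lambda).\tag{7}$$

*Chaining.* We approximate $\psi$ using larger and larger samples from $z$. Let $J\ge0$ be the least integer with $\mu2^{-J}\le\Lambda$. Since $\mu/\Lambda\le L$, we have $J=O(\log L)$.

For $1\le j\le J$, draw $V_j\sim\mathrm{Poi}(2^j\mu z)$. Given $S$, these are independent of each other and of $U$. Let $\psi^{(j)}$ be $g_{2^j\mu}(V_j)$ with each coordinate clipped to $[-\Lambda,\Lambda]$. Put $V_0=0$ and $\psi^{(0)}=0$.

On the support of $z$ we have $\psi=\nabla f(z)$, so clipping can only reduce the error there. Claim 1, Lemma 1(d) and (6) give
$$\mathbf E\|\psi^{(j)}-\psi\|_q^2\le4\mu2^{-j}+16\Lambda^2\,\mathbf E\rho(z-q)=O(\mu2^{-j}+\Lambda)\qquad(0\le j\le J).\tag{8}$$

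Fix $1\le j\le J$, and note that $\Lambda<2\mu2^{-j}$. The increment $\psi^{(j)}-\psi^{(j-1)}$ is a function of $(V_{j-1},V_j)$, and this pair is conditionally independent of $U$ given $S$. Therefore
$$\mathbf E\langle\psi^{(j)}-\psi^{(j-1)},\Delta\rangle=\mathbf E\langle\psi^{(j)}-\psi^{(j-1)},\Delta^{(j)}\rangle,\qquad\text{where }\Delta^{(j)}=\mathbf E[\hat U\mid V_{j-1},V_j]-q .$$
Mutual information is at most the expected divergence from any fixed reference law. Using Poisson laws with means proportional to $r$ as the reference,
$$I(U;V_{j-1},V_j)\le I(S;V_{j-1},V_j)\le2^{j+1}\mu\,\mathbf E\,\mathrm{KL}(z\|r).$$
By Lemma 1(f) and (7), $\mathbf E\rho(\Delta^{(j)})=O\big(2^j\mu\log(nN)/(\Lambda N)\big)$. We combine this with (8) through Lemma 1(c) and Cauchy–Schwarz. The factors $2^j$ cancel, leaving
$$\big|\mathbf E\langle\psi^{(j)}-\psi^{(j-1)},\Delta\rangle\big|=O(\theta+\theta^2),\qquad\text{where }\theta=\mu\sqrt{\frac{\log(nN)}{\Lambda N}}\le\frac{200}{\sqrt c\,C\log L}.$$
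For the remainder, Lemma 1(c), (4) and (8) give
$$\big|\mathbf E\langle\psi-\psi^{(J)},\Delta\rangle\big|=O\big(\sqrt{\Lambda L/N}+\Lambda L/N\big)=O(\sqrt c).$$
Summing, $|\varphi'(s)|=O\big(\sqrt c+J(\theta+\theta^2)\big)$. This is below $0.1$ once $c$ is small and then $C$ is large. ∎

**Claim 3.** *There is an absolute constant $C_1$ such that, if $p^N(A)\ge1/2$ and $b\ge1$, then*
$$\Pr_{X\sim p^{2N}}\big[K(X,A)<(nN)^{-C_1b}\big]\le e^{-b}.$$

*Proof.* We first treat a single pair. Let $\nu$ be a law on $\Sigma^2$ with $\kappa=\mathrm{KL}(\nu\|p^2)<\infty$. We construct a channel $Q_\nu$ that maps $\nu$ exactly to $p$ and satisfies
$$\mathbf E_{(x,x')\sim\nu}\,\mathrm{KL}\big(Q_\nu(\cdot\mid x,x')\,\|\,K_1(\cdot\mid x,x')\big)=O\big((\kappa+1/N)\log(nN)\big).\tag{9}$$

Let $p+v$ be the average of the two marginals of $\nu$. By Lemma 1(b), both $\rho_p(v)$ and $\rho_{p^2}(\nu-p^2)$ are at most $6\kappa$. Let $g_x$ be $v_x/p_x$ clipped to $[-1/2,1/2]$, with $g_x=0$ if $p_x=0$. Write $pg$ for the coordinatewise product. Comparing term by term,
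$$\|g\|_p^2\le\rho_p(v),\qquad\|pg-v\|_1\le2\rho_p(v).$$
Put $h(x,x')=g_x-g_{x'}$. Then $|h|\le1$ and $\|h\|_{p^2}^2=O(\kappa)$. Lemma 1(c) shows that $\mathbf E_\nu h^2=O(\kappa)$ as well.

Let $Q'$ output $x$ with probability $(1-h)/2$, and $x'$ otherwise. For any $\omega:\Sigma\to[-1,1]$, the mean of $\omega$ at the output is
$$\langle\omega,p+v\rangle-\tfrac12\mathbf E_\nu\big[h(x,x')(\omega_x-\omega_{x'})\big].$$
By Lemma 1(c), replacing $\nu$ with $p^2$ in the last expectation changes it by $O(\kappa)$. Since $\langle\mathbf 1,v\rangle=0$,
$$\tfrac12\mathbf E_{p^2}\big[h(x,x')(\omega_x-\omega_{x'})\big]=\langle\omega,pg\rangle-\langle\omega,p\rangle\langle\mathbf 1,pg\rangle=\langle\omega,v\rangle+O(\kappa).$$
So the output law of $Q'$ is within $O(\kappa)$ of $p$ in total variation. By maximal coupling, we can alter the output with overall probability $O(\kappa)$ so that its law is exactly $p$. This defines $Q_\nu$.

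Now pass from $Q_\nu$ to $Q'$, then to the fair choice between $x$ and $x'$, and then to $K_1$. The three expected squared Hellinger distances are at most $O(\kappa)$, $\mathbf E_\nu h^2$ and $2/N$. Since $K_1\ge1/(nN)$ everywhere, Lemma 1(e) gives (9).

Suppose the claim fails, and draw $X$ from $p^{2N}$ conditioned on the event in its statement. Let $\nu_i$ be the law of the $i$-th pair given the earlier pairs. By the chain rule, $\sum_i\mathbf E\,\mathrm{KL}(\nu_i\|p^2)\le b$.

Given $X$, generate $Y_1,\dots,Y_N$ independently, obtaining $Y_i$ by applying $Q_{\nu_i}$ to the $i$-th pair. Given the earlier pairs and the earlier outputs, $Y_i$ has law $p$. Hence $Y\sim p^N$. Summing (9),
$$\mathbf E\,\mathrm{KL}\big(\mathrm{law}(Y\mid X)\,\|\,K(X,\cdot)\big)=O(b\log(nN)).$$
By data processing, the divergence inside the expectation is at least
$$\Pr[Y\in A\mid X]\log\frac1{K(X,A)}-\log2.$$
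Its mean is therefore at least $\frac12C_1b\log(nN)-\log2$. This is a contradiction for large $C_1$. ∎

It remains to choose $N$ and check the two guarantees. Let $k,\tau$ be as in Algorithm 1 and put $\ell=\log\frac2{\beta\tau}$. Then $\ell=O(\log(1/\beta)\log(nN))$ and $L=O(k\log(nN))$. Let $N$ be $C_2$ times the expression in Theorem 1, rounded up. Both $\log(nN)$ and $\log L$ are $O(\lambda+\log C_2)$. So, for a large absolute constant $C_2$, the hypothesis of Claim 2 holds with $\eta/2$ in place of $\eta$.

**Correctness.** The noise in line 4 has magnitude below $k/2$, except with probability $e^{-\varepsilon k/2}\le\beta/2$.

Suppose the samples come from $p\in\mathcal P$. Then $p^N(A)\ge0.98$. Claim 3 with $b=\log(2/\beta)$ shows that $X\in B$ except with probability $\beta/2$. In particular $B$ is nonempty, and the algorithm accepts with probability at least $1-\beta$.

Suppose instead that they come from $q$ with $d_{\rm TV}(q,\mathcal P)\ge\alpha+\eta$. The channel $K$ maps $q^{2N}$ to $\tilde q^N$, where $d_{\rm TV}(\tilde q,q)\le1/N\le\eta/2$. If $X$ is within distance $k$ of some $x\in B$, then running $K$ on $X$ and on $x$ with the same coins gives outputs within distance $k$. So in that case $K(X,A^{+k})\ge K(x,A)\ge\tau$. By Markov's inequality and Claim 2,
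$$\Pr[d_H(X,B)\le k]\le\frac{\tilde q^N(A^{+k})}\tau\le\frac{e^{-\ell}}\tau=\frac\beta2 .$$
The algorithm therefore rejects with probability at least $1-\beta$.

**Privacy.** The set $B$ does not depend on the data, and changing one sample moves $d_H(X,B)$ by at most 1. Line 4 is the Laplace mechanism followed by a threshold, so it is $\varepsilon$-private on all datasets. ∎

## 6 Estimation and Tolerant Testing

Call a functional $\phi$ *Lipschitz* if $|\phi(p)-\phi(p')|\le d_{\rm TV}(p,p')$ for all distributions $p,p'$. The main example is $\phi(p)=d_{\rm TV}(p,\mathcal P)$, an estimate of which gives a tolerant tester. For these problems the simplest private algorithm is already close to the best.

**Theorem 2.** *Let $\phi$ be Lipschitz. Suppose some estimator with $m\ge2$ samples is within $\alpha$ of $\phi(p)$ with probability at least $2/3$, for every $p$. Let $X\sim p^M$, where*
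$$M\ge C\left(\frac{m\log m}\eta+\frac{\log(1/\beta)}{\eta^2}+\frac{\log(1/\beta)}{\eta\varepsilon}\right).$$
*Then $\phi(\hat X)+\mathrm{Laplace}(1/(\varepsilon M))$ is $\varepsilon$-private, and is within $2\alpha+\eta$ of $\phi(p)$ with probability at least $1-\beta$.*

The bound does not involve $n$. The factor $\log m$ cannot be dropped for this estimator. At constant accuracy, the distance to uniformity can be estimated from $O(n/\log n)$ samples [VV11], while the empirical distribution of $o(n)$ samples is always at distance $1-o(1)$ from uniform. We do not claim that the factor $1/\eta$ in the first term is optimal.

*Proof.* Changing one sample moves $\phi(\hat X)$ by at most $1/M$, which gives privacy. For accuracy, we perturb $p$ and $\hat X$ slightly so that the given estimator cannot tell them apart. By taking medians, we may assume that it fails with probability at most $0.01$. Put
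$$\mu=400m,\qquad d=\lceil\log_2(300\mu)\rceil,\qquad b=\frac d{4e},\qquad a=\frac\mu M\le b .$$

*Matching moments.* By the Markov brothers' inequality, every polynomial $P$ of degree at most $d$ satisfies
$$|P(a)-P(0)|\le a\cdot\frac{2d^2}b\max_{[0,b]}|P|=8e\,ad\,\max_{[0,b]}|P|.$$
By the Hahn–Banach and Carathéodory theorems, there is a finitely supported signed measure $\xi=\xi_+-\xi_-$ on $[0,b]$ with $\int P\,d\xi=P(a)-P(0)$ for all such $P$. Its total mass satisfies $\|\xi\|\le8e\,ad\le\eta/1600$. The measures
$$\sigma_0=\delta_0+\xi_+,\qquad\sigma_1=\delta_a+\xi_-$$
therefore have the same moments up to order $d$, and $\|\sigma_1-\sigma_0\|\le3$.

*Two random perturbations.* For a finitely supported measure $\sigma\ge0$ on $[0,b]$, define
$$R_\sigma=\sigma(\{0\})\,p+\sum_{y>0}\frac y\mu\,\Gamma_y,\qquad\text{with independent }\Gamma_y\sim\mathrm{Poi}\Big(\frac{\mu\,\sigma(\{y\})}y\,p\Big).$$
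Then $\mathbf E\|R_\sigma\|_1=\|\sigma\|$, and adding measures corresponds to adding independent vectors. Note that $R_{\delta_0}=p$, while $MR_{\delta_a}\sim\mathrm{Poi}(Mp)$. We generate the latter and $X$ from one stream of samples. This gives
$$\mathbf E\|R_{\sigma_0}-p\|_1\le\|\xi\|,\qquad\mathbf E\|R_{\sigma_1}-\hat X\|_1\le\|\xi\|+M^{-1/2}.$$
Both bounds are at most $\eta/800$. So each distance is at most $\eta/8$ with probability at least $0.99$. When this happens, the vector has mass at least $1/2$, and its normalization is within $\eta/8$ of $p$, respectively $\hat X$, in total variation.

*Their samples are indistinguishable.* Given $R_\sigma$, draw $V_\sigma\sim\mathrm{Poi}(\mu R_\sigma)$. Each point of $\Gamma_y$ contributes $\mathrm{Poi}(y)$ copies of itself. Sort the points by their number of copies. By Poisson splitting, $V_\sigma$ has the law of $\sum_{j\ge1}jZ_j$, where the $Z_j\sim\mathrm{Poi}(c_j(\sigma)\,p)$ are independent and
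$$c_j(\sigma)=\mu\int\frac{e^{-y}y^{j-1}}{j!}\,d\sigma(y).$$
Expanding $e^{-y}$ and using the matched moments,
$$d_{\rm TV}\big(\mathrm{law}(V_{\sigma_0}),\mathrm{law}(V_{\sigma_1})\big)\le\sum_{j\ge1}|c_j(\sigma_1)-c_j(\sigma_0)|\le3\mu\sum_{r>d}\frac{(2b)^r}{r!}\le3\mu2^{-d}\le0.01 .$$

*Conclusion.* Run the given estimator on $m$ points of $V_\sigma$ drawn without replacement, with an arbitrary output if there are too few. When $\|R_\sigma\|_1\ge1/2$, there are too few with probability at most $0.01$.

For $\sigma_0$, the output is within $\alpha+\eta/8$ of $\phi(p)$ with probability at least $0.97$. By the last display, the same holds for $\sigma_1$ with probability at least $0.96$. But for $\sigma_1$ the output is also within $\alpha+\eta/8$ of $\phi(\hat X)$ with probability at least $0.97$. Hence
$$\Pr\big[|\phi(\hat X)-\phi(p)|\le2\alpha+\eta/4\big]\ge0.93 .$$
By the bounded differences inequality, $\phi(\hat X)$ is within $\eta/4$ of its mean except with probability $\beta/2\le1/6$. The two events intersect, so the mean is within $2\alpha+\eta/2$ of $\phi(p)$. Finally, the Laplace noise has magnitude at most $\eta/4$ except with probability $\beta/2$. Adding the three errors completes the proof. ∎

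## References

[AAV18] A. Asadi, E. Abbe, S. Verdú. Chaining mutual information and tightening generalization bounds. NeurIPS 2018.

[ADK15] J. Acharya, C. Daskalakis, G. Kamath. Optimal testing for properties of distributions. NIPS 2015.

[ADKR19] M. Aliakbarpour, I. Diakonikolas, D. Kane, R. Rubinfeld. Private testing of distributions via sample permutations. NeurIPS 2019.

[ADR18] M. Aliakbarpour, I. Diakonikolas, R. Rubinfeld. Differentially private identity and equivalence testing of discrete distributions. ICML 2018.

[AKSZ18] J. Acharya, G. Kamath, Z. Sun, H. Zhang. INSPECTRE: Privately estimating the unseen. ICML 2018.

[ASZ18] J. Acharya, Z. Sun, H. Zhang. Differentially private testing of identity and closeness of discrete distributions. NeurIPS 2018.

[BLMT22] G. Blanc, J. Lange, A. Malik, L.-Y. Tan. On the power of adaptivity in statistical adversaries. COLT 2022.

[BV25] G. Blanc, G. Valiant. Adaptive and oblivious statistical adversaries are equivalent. STOC 2025. arXiv:2410.13548.

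[CDK17] B. Cai, C. Daskalakis, G. Kamath. Priv'IT: Private and sample efficient identity testing. ICML 2017. arXiv:1703.10127.

[CDKS18] C. Canonne, I. Diakonikolas, D. Kane, A. Stewart. Testing conditional independence of discrete distributions. STOC 2018.

[CG18] A. Chiesa, T. Gur. Proofs of proximity for distribution testing. ITCS 2018.

[CKMSU19] C. Canonne, G. Kamath, A. McMillan, A. Smith, J. Ullman. The structure of optimal private tests for simple hypotheses. STOC 2019.

[DDTZ26] E. Du, C. Dwork, P. Tankala, L. Zhang. Differentially private verification of distribution properties. arXiv:2604.10819.

[DGKPP21] I. Diakonikolas, T. Gouleakis, D. Kane, J. Peebles, E. Price. Optimal testing of discrete distributions with high probability. STOC 2021.

[DGPP18] I. Diakonikolas, T. Gouleakis, J. Peebles, E. Price. Sample-optimal identity testing with high probability. ICALP 2018.

[DL09] C. Dwork, J. Lei. Differential privacy and robust statistics. STOC 2009.

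[DMNS06] C. Dwork, F. McSherry, K. Nissim, A. Smith. Calibrating noise to sensitivity in private data analysis. TCC 2006.

[Eld18] R. Eldan. Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. Geom. Funct. Anal., 2018.

[HKMN23] S. Hopkins, G. Kamath, M. Majid, S. Narayanan. Robustness implies privacy in statistical estimation. STOC 2023.

[Kim26] I. Kim. Sharp minimax rates for smooth two-sample testing under central differential privacy. arXiv:2607.23974.

[LP11] G. Last, M. Penrose. Poisson process Fock space representation, chaos expansion and covariance inequalities. Probab. Theory Related Fields, 2011.

[LRSS25] E. Linder, S. Raskhodnikova, A. Smith, T. Steinke. Privately evaluating untrusted black-box functions. STOC 2025.

[Mar86] K. Marton. A simple proof of the blowing-up lemma. IEEE Trans. Inform. Theory, 1986.

[Mon08] A. Montanari. Estimating random variables from random sparse observations. European Trans. Telecommunications, 2008.

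[MOS13] E. Mossel, K. Oleszkiewicz, A. Sen. On reverse hypercontractivity. Geom. Funct. Anal., 2013.

[NR22] J. Niles-Weed, P. Rigollet. Estimation of Wasserstein distances in the spiked transport model. Bernoulli, 2022.

[NRS07] K. Nissim, S. Raskhodnikova, A. Smith. Smooth sensitivity and sampling in private data analysis. STOC 2007.

[Pan08] L. Paninski. A coincidence-based test for uniformity given very sparsely sampled discrete data. IEEE Trans. Inform. Theory, 2008.

[RT12] P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.

[SS26] G. F. Steinke, T. Steinke. Privately estimating black-box statistics. COLT 2026. arXiv:2510.00322.

[Val11] P. Valiant. Testing symmetric properties of distributions. SIAM J. Comput., 2011.

[VV11] G. Valiant, P. Valiant. The power of linear estimators. FOCS 2011.

[WY16] Y. Wu, P. Yang. Minimax rates of entropy estimation on large alphabets via best polynomial approximation. IEEE Trans. Inform. Theory, 2016.

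[Zha21] H. Zhang. Statistical inference in the differential privacy model. arXiv:2108.05000.
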